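\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\G}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stable van Dommelen--Shen singularities]{Stable van Dommelen--Shen Singularities for the 2D Prandtl Equations: Lagrangian Regularity, Blowup, and Profiles}
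\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every analytic periodic outer flow, we construct an open set of analytic data for which the 2D unsteady Prandtl equations develop the separation singularity predicted by van Dommelen and Shen in 1980. No symmetry is assumed. The tangential component of the Lagrangian flow stays $C^\infty$ up to the blowup time $T$, when it acquires a single critical point. The layer thickens like $(T-t)^{-1/4}$ over a length $(T-t)^{3/2}$, the tangential gradient grows like $(T-t)^{-7/4}$, and the rescaled velocity converges to the van Dommelen--Shen profile. For odd flows, we obtain the full 2D profile of a singularity previously described only on the symmetry axis. The proof lifts shock formation for the 1D Burgers equation to the boundary layer, in analogy with a construction of J.~Chen for 3D Euler. The outgoing property of the Burgers singularity, used in the complex domain, compensates for the loss of a tangential derivative. It yields energy estimates whose blowup rate does not depend on the number of derivatives, and integration along trajectories then removes the blowup.
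\end{abstract}

\maketitle

\section{Introduction}

How an unsteady boundary layer leaves a solid wall is a central question in the theory of flows at high Reynolds number. For $(x,y)\in\T\times\R_+$, with $\T=\R/2\pi\mathbb Z$, the layer is governed by the Prandtl equations
\begin{equation}\label{eq:P}
\begin{gathered}
u_t+uu_x+vu_y-u_{yy}=P,\qquad u_x+v_y=0,\\
u=v=0\ \text{ on } y=0,\qquad \lim_{y\to\infty}u=U(t,x),
\end{gathered}
\end{equation}
where $U$ is the given outer flow and $P=U_t+UU_x$. Two features make the singularities of \eqref{eq:P} hard to study. First, $v=-\int_0^yu_x$ loses a derivative in the direction without diffusion. Second, the expected singularity is carried to $y=\infty$.

Data that are monotone in $y$ give well-posed problems in classes of finite smoothness \cite{OS}. Without monotonicity, \eqref{eq:P} is locally well-posed for analytic and Gevrey data \cite{SC,DG}, and its linearization is ill-posed in Sobolev spaces \cite{GD}.

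Van Dommelen and Shen \cite{VS} computed the layer on an impulsively started cylinder in Lagrangian coordinates. They found that the tangential position $X$ of the particles stays regular, and that the solution breaks down when $X$ acquires a critical point. Taking this regularity as a hypothesis, one derives a self-similar eruption of length $(T-t)^{3/2}$ and height $(T-t)^{-1/4}$ \cite{VS2,VC}; see also \cite{ESC}. This has become the standard description of unsteady separation.

The first proof of blowup is due to E and Engquist \cite{EE}, for $U=0$. Kukavica, Vicol, and Wang \cite{KVW} treated nontrivial outer flows. Both arguments use solutions that vanish on the line $x=0$, where $-u_x$ solves a closed 1D nonlocal equation. Collot, Ghoul, Ibrahim, and Masmoudi \cite{CGIM} found the stable blowup profile of that equation. They also showed that odd analytic solutions persist in a neighborhood of the axis of width $(T-t)^{7/4}$. Their singularity has height $(T-t)^{-1/2}$, so it differs from that of \cite{VS}. For the \emph{inviscid} Prandtl system, the trajectories solve an ODE and the regularity of $X$ is automatic. In that case Collot, Ghoul, and Masmoudi \cite{CGM} proved that the van Dommelen--Shen singularity is generic.

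\subsection{Motivation}

These works leave two questions about the viscous system.

\begin{ques}\label{q1}
Does \eqref{eq:P} have solutions that form the van Dommelen--Shen singularity? Does $X$ stay smooth up to the singular time, and is the singularity stable under perturbations without symmetry?
\end{ques}

\begin{ques}\label{q2}
Can the 1D blowup on a symmetry axis be lifted to a solution on the whole domain that exists up to the blowup time? What is its 2D profile?
\end{ques}

The theme of lifting comes from the recent work of Chen \cite{Chen} on axisymmetric Euler. There, a singularity of a 1D model is lifted to three dimensions. Incompressibility turns compression along the line into strong expansion across it, and the expansion weakens the transverse derivatives. Moreover, the self-similar flow is outgoing, which leaves only finitely many modes to be controlled; see also \cite{CH}. We show that these two mechanisms have analogues for \eqref{eq:P}.

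\subsection{Main result}

We assume that $U$ is real for real $x$, periodic, and holomorphic in $|\Im x|<1$, with all derivatives bounded for $t\in[0,1]$. Set
\[
\Omega_\rho=\{(x,y):|\Im x|<\rho,\ |\arg y|<\rho\},\qquad
\|f\|_{\rho,k}=\sum_{|\beta|\le k}\sup_{\Omega_\rho}e^{\Re y}|\pa^\beta f|,
\]
for $f$ holomorphic in $\Omega_\rho$ and periodic in $x$. A smooth real solution on $[0,T)$ is \emph{analytic} if, for each $t_1<T$, there is $\rho>0$ such that $u(t)$ extends holomorphically to $\Omega_\rho$ and every derivative of $u-U$ is $O(e^{-\rho|y|})$ there, uniformly on $[0,t_1]$. A datum is \emph{compatible} if it vanishes on the wall together with all time derivatives computed from the equation.

We label particles by an area-preserving diffeomorphism $\Phi_0$ of $\T\times[0,\infty)$. Thus $(X,Y)(t,a,b)$ is the position at time $t$ of the particle that starts at $\Phi_0(a,b)$.

The two profiles are explicit; compare \cite{VS2,VC,CGM}. Let
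\begin{equation}\label{eq:F}
F_1(\sa,\sbb)=\sa+\sa^3+\sbb^2,\qquad F_2(\sa,\sbb)=\sa+\sa^3+\sa\sbb^2,
\end{equation}
and let $\sa_i(\xi,\sbb)$ be the real root of $F_i(\sa,\sbb)=\xi$. Define
\begin{equation}\label{eq:profile}
H_i(\xi,\sbb)=\int_{-\infty}^{\sbb}\pa_\xi\sa_i(\xi,s)\,ds,\qquad
\cY_i(\xi)=H_i(\xi,\infty),\qquad
\Theta_i\big(\xi,H_i(\xi,\sbb)\big)=-\sa_i(\xi,\sbb).
\end{equation}
The function $\Theta_i(\xi,\eta)$ is defined for $0<\eta<\cY_i(\xi)$, and $\Theta_1$ is the van Dommelen--Shen profile.

Our first theorem answers Question \ref{q1}.

\begin{thm}\label{thm:main}
For every outer flow $U$, there exist a real analytic labeling $\Phi_0$, a compatible analytic datum $\bar u_0$, an integer $k$, and $\e>0$ with the following property. Let $u_0$ be a real compatible datum such that $f=(u_0-\bar u_0)\circ\Phi_0$ satisfies
\begin{equation}\label{eq:open}
\|f\|_{1/10,k}<\e,\qquad \|f\|_{1/10,j}<\infty\quad\text{for all }j.
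\end{equation}
Then \eqref{eq:P} has a unique analytic solution, its maximal time of existence $T$ is finite, and the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item \textbf{Lagrangian regularity.} The map $X$ is $C^\infty$ on $[0,T]\times\T\times[0,\infty)$, with bounded derivatives. Its gradient in $(a,b)$ vanishes at exactly one point $(T,p_*)$, which is not on the wall. Put $x_*(t)=X(t,p_*)$. All $\pa_y^ju$ stay bounded, the wall shear is smooth up to $t=T$, and $u$ extends smoothly to $t=T$ for $x\ne x_*(T)$.

\item \textbf{Profile.} There are $c_x,c_y>0$ such that, as $d=T-t\to0$,
\begin{equation}\label{eq:conv}
\frac{u\big(t,\ x_*(t)+c_xd^{3/2}\xi,\ c_yd^{-1/4}\eta\big)-\dot x_*(t)}{c_xd^{1/2}}\longrightarrow\Theta_1(\xi,\eta),
\end{equation}
locally uniformly in $\{0<\eta<\cY_1(\xi)\}$.

\item \textbf{Separation and blowup rate.} For some $c_*>0$, locally uniformly in $\xi$,
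\[
d^{1/4}\int_0^\infty(U-u)\big(t,x_*(t)+c_xd^{3/2}\xi,y\big)\,dy\longrightarrow c_*\cY_1(\xi).
\]
Moreover, $\|u_x(t)\|_{L^\infty}\asymp(T-t)^{-7/4}$ as $t\to T$.
\end{enumerate}
\end{thm}

Our second theorem answers Question \ref{q2}.

\begin{thm}\label{thm:odd}
Suppose that $U$ is odd in $x$. There exist $\Phi_0$, an odd compatible analytic datum $\bar u_0$, $k$, and $\e>0$ such that, for every odd real compatible $u_0$ satisfying \eqref{eq:open}, the analytic solution blows up at a finite time $T$. Statement \emph{(i)} holds with $x_*\equiv0$. There are $c_x,c_y>0$ such that, as $d=T-t\to0$,
\begin{equation}\label{eq:conv2}
\frac{u(t,c_xd^{3/2}\xi,c_yd^{-1/2}\eta)}{c_xd^{1/2}}\to\Theta_2(\xi,\eta),\qquad
-d\,u_x(t,0,c_yd^{-1/2}\eta)\to\sin^2\eta,
\end{equation}
locally uniformly in $\{0<\eta<\cY_2(\xi)\}$ and in $(0,\pi)$, respectively.
\end{thm}

The second limit in \eqref{eq:conv2} is the 1D profile of \cite{CGIM}. To the best of our knowledge, Theorem \ref{thm:main} is the first construction of the van Dommelen--Shen singularity for the viscous equations, and the first blowup result for \eqref{eq:P} on an open set of data.

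\begin{remark}[\bf Set of initial data]
Every small real $f$ that is flat at the wall is allowed in \eqref{eq:open}, and no parameter has to be tuned. The data have a large gradient and $T$ is small. We do not treat the particular datum computed in \cite{VS}. In view of \cite{GD}, one should not expect stability in a Sobolev topology.
\end{remark}

\subsubsection{\bf Lifting the Burgers singularity}
On each material line $b=\mathrm{const}$, the velocity solves a forced Burgers equation. The lines interact only through $\pa_y=m\pa_b$, where $m=X_a$. A Burgers shock forms when $m$ vanishes. By incompressibility, the distance between neighboring lines is $1/m$, so the compression that creates the shock also switches off the interaction. This is the analogue of the anisotropic mechanism in \cite{Chen}.

\subsubsection{\bf Outgoing flow $\Rightarrow$ a fixed loss}
The Burgers singularity has length $(T-t)^{3/2}$ and slope $-(T-t)^{-1}$. Its self-similar flow is outgoing because $\frac32>1$. We use this inequality in the imaginary direction: complex trajectories leave the strip $|\Im x|\le\delta(T-t)^{3/2}$. The resulting flux pays for the derivative lost through $v$. What remains is a growth $(T-t)^{-C}$ of the energy, with $C$ independent of the order of differentiation.

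We use no theorem from \cite{Chen}, and the proof borrows several known ideas. Coordinates based on material lines appear in \cite{Za,Br}, shrinking strips in \cite{SC}, and good unknowns in \cite{Al}. Recovering bounded low-order norms from singular top-order energies is the idea of Christodoulou's descent scheme \cite{Ch}.

\subsection{Further questions}
It remains open whether $X$ stays smooth up to the first singular time of \emph{every} analytic solution. The role of these singularities in the inviscid limit of Navier--Stokes is also open.

\subsection{Organization}
Section \ref{sec:setup} states the lifting theorem and outlines the proofs. Section \ref{sec:strip} contains the estimates on strips, and Section \ref{sec:EE} the main energy estimates. We prove the lifting theorem in Section \ref{sec:constr}, and Theorems \ref{thm:main} and \ref{thm:odd} in Section \ref{sec:blowup}. Local well-posedness is proved in Appendix \ref{app}.

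\section{The lifting problem and proof ideas}\label{sec:setup}

\subsection{Lagrangian formulation and material lines}
Let $\{f,g\}=f_ag_b-f_bg_a$ in the labels $(a,b)$. Since $(X,Y)$ preserves area, $\pa_y=\{X,\cdot\}$. As in \cite{VS}, system \eqref{eq:P} becomes
\begin{equation}\label{eq:Lag}
X_{tt}=P(t,X)+\{X,\{X,X_t\}\},\qquad X_t|_{b=0}=0,\qquad (X,X_t)|_{t=0}=(X_0,U_0),
\end{equation}
where $\Phi_0=(X_0,Y_0)$ and $U_0=u_0\circ\Phi_0$.

Put $m=X_a$, $n=X_b$, and $\ell=\log m$. While $m>0$, we may use $(t,x,b)$ as independent variables. In these variables, the Lagrangian derivatives $\pa_t,\pa_a,\pa_b$ and the Eulerian derivative $\pa_y$ are, respectively,
\begin{equation}\label{eq:fields}
\cD=\pa_t+u\pa_x,\qquad A=m\pa_x,\qquad B=\pa_b+n\pa_x,\qquad D=m\pa_b=mB-nA.
\end{equation}
The fields $\cD,A,B$ commute, and they map $x$ to $u,m,n$. We write $\om=Du$. Equation \eqref{eq:Lag} reads
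\begin{equation}\label{eq:SL}
\cD u=P+D^2u,\qquad \cD\ell=\pa_xu,\qquad u|_{b=0}=0.
\end{equation}

Conversely, let $(u,\ell)$ solve \eqref{eq:SL} with the data given by $(X_0,U_0)$. Solving $\cD a=0$ recovers the label $a$, and $m\pa_xa=1$. Then
\begin{equation}\label{eq:Y}
Y(t,x,b)=\int_0^b\frac{db'}{m(t,x,b')},\qquad v=\cD Y
\end{equation}
define an area-preserving flow and a solution of the equations in \eqref{eq:P}.

\subsection{The lifting theorem}
A \emph{Lagrangian datum} is a real pair $(X_0,U_0)$, compatible for \eqref{eq:Lag}, such that
\[
[X_0,U_0]_j:=\|X_0-a\|_{1/20,j}+\|U_0-U(0,a)\|_{1/20,j}<\infty\quad\text{for all }j.
\]

\begin{thm}[\bf Regularity up to the first shock]\label{thm:lift}
Given $L\ge1$ and $\kappa\in(0,1)$, there is $k\ge8$ such that, for every $L'$, there are $\tau_*,K>0$ with the following property. Let $(X_0,U_0)$ be a Lagrangian datum with $[X_0,U_0]_8\le L$ and $[X_0,U_0]_k\le L'$. Assume that, for real labels,
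\begin{equation}\label{eq:compress}
0<\tau_0:=\inf\pa_aX_0\le\tau_*,\qquad
\pa_aX_0\le\kappa\ \Longrightarrow\ b>1\ \text{ and }\ |\pa_aU_0+1|\le\tfrac1{20}.
\end{equation}
Then \eqref{eq:P} has a unique analytic solution with this datum on an interval $[0,T)$, $T\le2\tau_0$, and $\inf X_a(t)$ is positive and tends to $0$ as $t\to T$. The map $X$ is $C^\infty$ on $[0,T]\times\T\times[0,\infty)$, with bounded derivatives. We have $|\nabla X_t|\le K$ everywhere, and the derivatives of $X$ of orders $1$ to $6$ are bounded by $K$ for $b\ge1$.
\end{thm}

The constant $K$ does not depend on $\tau_0$. No assumption is made on the shape of $X_a$ near its minimum.

\subsection{Outline of proofs}

\subsubsection*{\bf Step 1. The outgoing strip}
Let $\tau(t)=\inf m$. Since $m\ge0$ has bounded second derivatives, $|Am|\les m^{1/2}$. Hence $m$ varies little across the strip $|\Im x|\le\delta\tau^{3/2}$. On this strip $D^2$ is dissipative and the flow is outgoing.

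\subsubsection*{\bf Step 2. Energy estimates}
We apply $N$ Lagrangian derivatives. The top-order terms form a linear system that does not depend on $N$, and its energy grows at the rate $C/\tau$. All terms that depend on $N$ have bounded coefficients, because \eqref{eq:Lag} contains no negative power of $m$.

\subsubsection*{\bf Step 3. Integration along trajectories}
One of the derivatives is $\cD$. Integrating a fixed number of times along trajectories therefore removes the factor $\tau^{-C}$. For large $N$, this closes a bootstrap argument and proves Theorem \ref{thm:lift}.

\subsubsection*{\bf Step 4. Choice of material lines}
A zero of $X_a$ may only mean that a material line overturns. It is a singularity of \eqref{eq:P} when $X_b$ vanishes there as well. We meet this one condition by tilting the labels, which does not change $u_0$. The profiles then follow from Taylor's formula.

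\subsection{Notations}
Fix a smooth $\phi(b)$ with $\phi=0$ for $b\le\frac12$ and $\phi=1$ for $b\ge1$. Let $\ell_e(t,x)$ solve $\pa_t\ell_e+U\pa_x\ell_e=U_x$ with constant initial value. This value is $0$, except in Section \ref{sec:analytic}. For the short times considered, $\ell_e$ is holomorphic in $|\Im x|\le\frac12$. In Sections \ref{sec:strip}--\ref{sec:constr} and the appendix, $\pa_x$ and $\pa_b$ refer to the variables $(t,x,b)$, and functions of $x$ are holomorphic. All constants may depend on $U$.

\section{Estimates on shrinking strips}\label{sec:strip}

Let $r(t)\in(0,\frac12]$ be Lipschitz, and let $S_r=\{x\in\mathbb C/2\pi\mathbb Z:|\Im x|\le r\}$. Let $\varpi(b)$ be either $1$ or $e^{-|b-b_0|}$ with $b_0\ge0$. Using area measure on $S_r$, we define
\[
\la f,g\ra=\frac1{2r}\int_0^\infty\!\!\int_{S_r}f\bar g\,\varpi,\qquad \|f\|^2=\la f,f\ra,\qquad
\|f\|_\pa^2=\frac12\sum_\pm\int_0^\infty\!\!\int_{\Im x=\pm r}|f|^2\varpi .
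\]
We say that the flow is \emph{outgoing at rate $\gamma$} if
\begin{equation}\label{eq:out}
|\Im u|\le-r'-\gamma r\qquad\text{on }|\Im x|=r.
\end{equation}

\begin{lem}\label{lem:basic}
If \eqref{eq:out} holds, then
\begin{equation}\label{eq:T}
\tfrac d{dt}\|f\|^2+\gamma\|f\|_\pa^2\le\big(2\|\pa_xu\|_{L^\infty}+|r'|/r\big)\|f\|^2+2\Re\la\cD f,f\ra .
\end{equation}
For all $f,g$, we have
\begin{equation}\label{eq:H}
2r\,|\la\pa_xf,g\ra|\le\|f\|_\pa\|g\|_\pa,\qquad
\|f\|_{L^\infty}\les\sup_{b_0}\sum_{j\le2,\ i\le1}\|\pa_x^j\pa_b^if\|,
\end{equation}
with an absolute constant. If $|\arg m|\le\pi/8$, $w|_{b=0}=0$, and $z=Dw+h$, then
\begin{equation}\label{eq:V}
\Re\la Dz,w\ra\le-\tfrac12\|z\|^2+3\|h\|^2+3\big(\|m\|_{L^\infty}+\|\pa_bm\|_{L^\infty}\big)^2\|w\|^2 .
\end{equation}
\end{lem}

\begin{proof}
For holomorphic $f$, the function $2\Re(u\,\pa_xf\,\bar f)$ is the derivative of $|f|^2$ along the planar field $(\Re u,\Im u)$, whose divergence is $2\Re\pa_xu$. The divergence theorem gives \eqref{eq:T}.

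On the Fourier mode $e^{ikx}$, the two squared norms have the weights $\sinh(2rk)/(2rk)$ and $\cosh(2rk)$. This gives the first inequality in \eqref{eq:H}. The first weight is at least $ce^{2r|k|}/(1+|k|)$. Cauchy--Schwarz in $k$ and the Sobolev inequality in $b$ then give the second inequality.

Integrating by parts in $b$, we find
\[
\la Dz,w\ra=-\big\la (m/\bar m)z,\ z-h\big\ra-\big\la(\pa_bm+m\varpi'/\varpi)z,\ w\big\ra .
\]
Since $\Re(m/\bar m)\ge0.7$ and $|\varpi'|\le\varpi$, Young's inequality gives \eqref{eq:V}.
\end{proof}

\begin{lem}[\bf Stability]\label{lem:stab}
Let $(u,\ell)$ solve \eqref{eq:SL} on $S_{r(t)}$ for $t\in[t_0,t_1]$. Assume that $|\Im\ell|\le\pi/8$ and that \eqref{eq:out} holds with a constant $\gamma>0$. Let $(\tilde u,\tilde\ell)$ satisfy the boundary condition and solve the equations up to a residual $R$. Suppose that both pairs, their first derivatives in $x,b$, and $\pa_b^2u,\pa_b^2\tilde u$ are bounded. Then
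\[
\sup_{[t_0,t_1]}\|(u-\tilde u,\ell-\tilde\ell)\|\les\|(u-\tilde u,\ell-\tilde\ell)(t_0)\|+\sup_{[t_0,t_1]}\|R\|.
\]
The constant depends on these bounds, $\gamma$, and $r$, but not on $b_0$.
\end{lem}

\begin{proof}
Put $w=u-\tilde u$, $\mu=\ell-\tilde\ell$, and $z=e^\ell\pa_bu-e^{\tilde\ell}\pa_b\tilde u$. Then
\[
\cD w=Dz+O(|w|+|\mu|+|R|),\qquad z=Dw+O(|\mu|),\qquad \cD\mu=\pa_xw+O(|w|+|R|).
\]
Apply \eqref{eq:T} and \eqref{eq:V} to $\|w\|^2+c^2\|\mu\|^2$, with $c=\gamma\min r$. By \eqref{eq:H}, the boundary terms absorb $2c^2|\la\pa_xw,\mu\ra|$. Gronwall's inequality concludes the proof.
\end{proof}

We record two consequences.

\emph{Uniqueness.} If $(u,\ell)$ is real for real $x$, then $|\Im u|+|\Im\ell|\les|\Im x|$. The hypotheses hold for $r=r_0e^{-Ct}$, with $r_0$ small and $C$ large. Thus real solutions that are holomorphic in some strip, with bounded derivatives, are determined by their data.

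\emph{Decay.} The pair $(\phi U,\ell_e)$ has a residual supported in $b\le1$. If $(u-U,\ell-\ell_e)$ decays exponentially in $b$ at time $t_0$, then its norm with weight $e^{-|b-b_0|}$ decays exponentially in $b_0$ at later times. By interpolation, its derivatives decay exponentially as long as those of the next order are bounded.

For the local theory, we take $\varpi=1$ and set
\begin{equation}\label{eq:N}
\cN^2=\sum_{i\le1,\ i+j\le5}\|\pa_x^j\pa_b^i(u-\phi U,\ \ell-\ell_e)\|^2 .
\end{equation}

\begin{prop}[\bf Local existence]\label{prop:LWP}
Let $(u,\ell)(t_0)$ be compatible and smooth on $S_{r_0}\times[0,\infty)$, and not necessarily real. Assume that all derivatives of $(u-U,\ell-\ell_e)(t_0)$ decay exponentially, and that
\[
|\Im u(t_0)|\le\beta_0<\beta,\qquad |\Im\ell(t_0)|\le\pi/16 .
\]
Then \eqref{eq:SL} has a solution for $0\le t-t_0\le\Delta$ and $|\Im x|<r_0-\beta(t-t_0)$, with $|\Im u|\le\frac12(\beta_0+\beta)$ and $|\Im\ell|\le\pi/8$. It is real if the datum is real. The time $\Delta>0$ depends only on $r_0,\beta_0,\beta$ and $\cN(t_0)$, locally uniformly. At any positive distance from the edges of the strip, each derivative of the solution is bounded in terms of finitely many bounds for the datum.
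\end{prop}

The proof is in Appendix \ref{app}. It is important that the strip shrinks at a speed determined by $\Im u$, which is much smaller than $|u|$.

\section{Energy estimates in Lagrangian derivatives}\label{sec:EE}

In this section, the datum satisfies the assumptions of Theorem \ref{thm:lift}.

\subsection{Bootstrap assumption}
The fields $\G=(\cD,A,\phi B)$ commute and are tangent to the wall. We call the following functions \emph{quantities}:
\[
\G^\beta x\ \ (\beta\ne0)\ \text{ and }\ \G^\beta u,\ \text{ of order }|\beta|;\qquad
\G^\beta\om\ \text{ and }\ \G^\beta n,\ \text{ of order }|\beta|+1 .
\]
By \eqref{eq:Lag}, their initial values are polynomials in the derivatives of $X_0,U_0,P,\phi$. Let $M_j\ge1$ bound the initial values of the quantities of order at most $j$. We take $M_j$ nondecreasing in $j$ and depending only on $[X_0,U_0]_{2j+2}$.

Let $N$ be a large even integer, to be fixed below, and let $k=2N+2$. Constants $C$ depend only on $L$ and $\kappa$. Constants $K$ may also depend on $N$ and $L'$. None depends on $\tau_0$. For a small $\delta=\delta(L)$, put
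\[
\tau(t)=\inf_{x\in\T,\ b\ge0}m,\qquad r(t)=\delta\tau(t)^{3/2},\qquad
\cS(t_1)=\{0\le t\le t_1,\ x\in S_{r(t)},\ b\ge0\}.
\]
We assume that $t_1\le2\tau_0$, that $\tau>0$ on $[0,t_1]$, that the solution is smooth on $\cS(t_1)$ with bounded derivatives, and that
\begin{equation}\label{eq:boot}
|q|\le M_j+1\quad\text{on }\cS(t_1),\quad\text{for every quantity $q$ of order }j\le N/2+2 .
\end{equation}

\subsection{The outgoing property}

\begin{lem}\label{lem:out}
If $\delta$ and $\tau_*$ are small, then $-1.1\le\tau'\le-0.9$ almost everywhere. On $\cS(t_1)$, we have
\begin{equation}\label{eq:geom}
\Big|\frac{m(t,x,b)}{m(t,\Re x,b)}-1\Big|\le\frac1{10},\qquad |Am|\le C|m|^{1/2},\qquad |\pa_xu|\le\frac5{4\tau},
\end{equation}
and $|m|\ge\kappa/4$ for $b\le1$. The flow is outgoing at rate $1/(10\tau)$, and
\begin{equation}\label{eq:geom2}
|\pa_x\ell|\le C\tau^{-3/2},\qquad |\pa_bm|\le C\tau^{-1/2}.
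\end{equation}
\end{lem}

\begin{proof}
We use \eqref{eq:boot} only for orders at most $3$. Along real trajectories, $m$ and $Au$ change by at most $C\tau_0$. By \eqref{eq:compress}, real points with $m\le\kappa/2$ satisfy $b>1$ and $|Au+1|\le\frac1{15}$. Since $\cD m=Au$, the bounds on $\tau'$ follow.

Fix a real $x_0$ and put $m_0=m(t,x_0,b)\ge\tau$. A nonnegative function with bounded second derivative satisfies $|f'|^2\le2f\sup|f''|$. Applied in the variable $a$, this gives $|Am(x_0)|\le Cm_0^{1/2}$. We move from $x_0$ in the imaginary direction, using
\[
\pa_xm=Am/m,\qquad \pa_x(Am)=A^2m/m .
\]
As long as $|m-m_0|\le m_0/10$, we obtain
\[
|Am|\le Cm_0^{1/2}+Cr/m_0\le Cm_0^{1/2},\qquad |m-m_0|\le Crm_0^{-1/2}\le C\delta m_0 .
\]
These constants depend only on $L$. For small $\delta$, the first two bounds in \eqref{eq:geom} follow by continuity.

On the same segment, $Au$ changes by at most $Cr/m_0\le C\tau^{1/2}$. If $m_0\le\kappa/2$, then $|\pa_xu|=|Au|/|m|\le1.1/(0.9\tau)$. Otherwise $|\pa_xu|\le C\le1/\tau$. This proves \eqref{eq:geom}. Since $u$ is real for real $x$,
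\begin{equation}\label{eq:speeds}
|\Im u|\le1.25\,\frac r\tau,\qquad 1.35\,\frac r\tau\le-r'\le1.65\,\frac r\tau .
\end{equation}
This is \eqref{eq:out}. Finally, $\pa_x\ell=Am/m^2$ and $\pa_bm=An-nAm/m$, which gives \eqref{eq:geom2}.
\end{proof}

At $t=0$, the same argument applies to the ODE $da/dx=1/\pa_aX_0$. After decreasing $\delta$, it shows that the inverse of $X_0(\cdot,b)$ extends to $S_{2r(0)}$, with $|\Im a|\le C\tau_0^{1/2}$. Hence the datum for \eqref{eq:SL} is defined on this strip and satisfies \eqref{eq:geom} there.

By \eqref{eq:speeds}, complex trajectories $\dot x=u$ that end in $\cS(t_1)$ stay in $\cS(t_1)$ at all earlier times. Also, \eqref{eq:T} becomes
\begin{equation}\label{eq:T2}
\frac d{dt}\|f\|^2+\frac1{10\tau}\|f\|_\pa^2\le\frac5\tau\|f\|^2+2\Re\la\cD f,f\ra .
\end{equation}

\subsection{Commutators and good unknowns}
Near the wall, we recover $B$ from the equation. By \eqref{eq:fields} and $D\om=\cD u-P$,
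\begin{equation}\label{eq:B}
Bx=n,\qquad Bu=\phi Bu+\frac{1-\phi}m(\om+nAu),\qquad
B\om=\phi B\om+\frac{1-\phi}m(\cD u-P+nA\om).
\end{equation}
Here $1/m$ occurs only where it is bounded. Since $[\phi B,B]=-\phi'B$, we also have
\begin{equation}\label{eq:Bcomm}
B\G^\alpha f=\G^\alpha Bf+\sum_{|\beta|<|\alpha|}c_{\alpha\beta}(b)\,\G^\beta Bf,
\end{equation}
with smooth bounded coefficients.

For $|\alpha|=N$, we define $\cC_\alpha f$ by
\begin{equation}\label{eq:Cdef}
\G^\alpha Df=D\G^\alpha f+\{\G^\alpha x,f\}+\cC_\alpha f,\qquad \{g,f\}=Ag\,Bf-Bg\,Af .
\end{equation}
Let $Q$ be $1$ plus the sum of the absolute values of all quantities of order at most $N$.

\begin{lem}\label{lem:comm}
On $\cS(t_1)$, we have
\[
|\cC_\alpha u|+|\G^\alpha P|\le KQ,\qquad |\cC_\alpha\om|\le KQ+K\sum_{|\beta|=N}|\G^\beta\om| .
\]
\end{lem}

\begin{proof}
Apply the Leibniz rule to $Df=mBf-nAf$, and use \eqref{eq:Bcomm} for $f$ and for $x$. This shows that $\cC_\alpha f$ is a combination, with bounded coefficients, of
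\[
\G^\beta m\cdot\G^{\beta'}Bf,\qquad \G^\beta n\cdot\G^{\beta'}Af,\qquad |\beta|,|\beta'|\le N-1,\quad |\beta|+|\beta'|\le N .
\]
We substitute \eqref{eq:B} and expand. In each monomial, at most $N$ derivatives are distributed among quantities of order at most $2$. Hence at most one factor has order greater than $N/2+2$, and the others are bounded by \eqref{eq:boot}. All factors have order at most $N$, except for $\G^\beta\om$ with $|\beta|=N$, which occurs only when $f=\om$. The chain rule gives the bound for $\G^\alpha P(t,x)$ in the same way.
\end{proof}

The bracket in \eqref{eq:Cdef} contains $N+1$ derivatives of $x$. For each $|\alpha|=N$, we introduce
\begin{equation}\label{eq:good}
\psi=\frac{\G^\alpha x}m,\qquad \mu=A\psi,\qquad f^\sharp=\G^\alpha f-\psi Af,\qquad w=u^\sharp,\qquad z=\om^\sharp .
\end{equation}
Since $ADf=DAf+\{m,f\}$, we have
\[
\{m\psi,f\}+D(\psi Af)-\psi ADf=m\{\psi,f\}+D\psi\,Af=A\psi\,Df .
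\]
Together with \eqref{eq:Cdef}, this gives $(Df)^\sharp=Df^\sharp+\mu Df+\cC_\alpha f$. Moreover, $\cD\psi=w/m$, and so $(\cD u)^\sharp=\cD w+w\pa_xu$. Applying $\sharp$ to $\cD u=P+D\om$ and to $\om=Du$, we obtain
\begin{equation}\label{eq:top}
\begin{aligned}
\cD w&=Dz-w\pa_xu+\mu D\om+\cC_\alpha\om+P^\sharp,&\qquad z&=Dw+\mu\om+\cC_\alpha u,\\
\cD\mu&=\pa_xw-w\pa_x\ell,& \cD\psi&=w/m .
\end{aligned}
\end{equation}
On the wall, $\G^\alpha u=Au=0$, and hence $w=0$.

\subsection{The top-order estimate}
Take $\varpi=e^{-|b-b_0|}$ and $\e_1=\delta/10$. We define
\[
E=1+\sum_{|\alpha|=N}\big(\|w_\alpha\|^2+\|\psi_\alpha\|^2+\e_1^2\tau\|\mu_\alpha\|^2\big)+\sum_q\|q\|^2,
\]
where $q$ runs over the quantities $\G^\beta x,\G^\beta u,\G^\beta\om,\G^\beta n$ with $|\beta|\le N-1$.

\begin{prop}\label{prop:EE}
There is $C_1$, independent of $N$, such that $E\le K\tau^{-C_1}$ on $[0,t_1]$, uniformly in $b_0$.
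\end{prop}

\begin{proof}
Put $Z^2=\sum_\alpha\|z_\alpha\|^2$. By \eqref{eq:good}, $\|Q\|\le KE^{1/2}$, and $\|\G^\beta\om\|\le Z+KE^{1/2}$ for $|\beta|=N$. Lemma \ref{lem:comm} gives
\begin{equation}\label{eq:low}
\|\cC_\alpha u\|+\|P^\sharp\|\le KE^{1/2},\qquad \|\cC_\alpha\om\|+\|\cD q\|\le K(E^{1/2}+Z).
\end{equation}
For $q=\G^\beta n$, we have used $\cD q=\G^\beta Bu$ and \eqref{eq:B}.

We apply \eqref{eq:T2} to each term of $E$. By \eqref{eq:V}, \eqref{eq:geom2}, and $|\om|+|D\om|\le C$,
\[
\Re\la Dz-w\pa_xu+\mu D\om,\ w\ra\le-\tfrac12\|z\|^2+\frac C\tau\|w\|^2+C\|\mu\|^2+KE .
\]
The term that loses a derivative is controlled by \eqref{eq:H}. Since $r=\delta\tau^{3/2}$,
\[
2\e_1^2\tau|\la\pa_xw,\mu\ra|\le\frac{\e_1}{\delta\tau}\|w\|_\pa\cdot\e_1\tau^{1/2}\|\mu\|_\pa
\le\frac1{20\tau}\big(\|w\|_\pa^2+\e_1^2\tau\|\mu\|_\pa^2\big).
\]
This is absorbed by the boundary terms in \eqref{eq:T2}. Next, \eqref{eq:geom} and \eqref{eq:geom2} give
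\[
\tau|\la w\pa_x\ell,\mu\ra|+|\la w/m,\psi\ra|\le\frac C\tau\big(\|w\|^2+\tau\|\mu\|^2+\|\psi\|^2\big).
\]
The term $\e_1^2\tau'\|\mu\|^2$ is nonpositive. In these bounds, each term with a constant $C$ involves only the unknowns with the same index $\alpha$, so summing over $\alpha$ does not change $C$. Using \eqref{eq:low} for the remaining terms, we get
\[
E'+Z^2\le\frac C\tau E+KE+KE^{1/2}Z,\qquad\text{and hence}\qquad E'\le\Big(\frac C\tau+K\Big)E .
\]
Since $\tau'\le-0.9$ and $E(0)\le K\tau_0^{-4}$, Gronwall's inequality proves the result.
\end{proof}

\subsection{Integration along trajectories}

\begin{prop}\label{prop:descent}
There is an integer $J$, independent of $N$, such that every quantity of order at most $N-J-3$ changes by at most $K\tau_0$ along each trajectory in $\cS(t_1)$.
\end{prop}

\begin{proof}
First let $q$ be $\G^\beta x$, $\G^\beta u$, or $\G^\beta\om$, of order at most $N-3$. We write $\pa_x=m^{-1}A$ and $\pa_b=B-nm^{-1}A$, and use \eqref{eq:B} and \eqref{eq:Bcomm}. Counting factors as in Lemma \ref{lem:comm}, we obtain
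\[
|\pa_x^j\pa_b^iq|\le K\tau^{-5}Q\qquad(j\le2,\ i\le1).
\]
Fix an integer $J\ge6+C_1/2$. By \eqref{eq:H} and Proposition \ref{prop:EE}, $|q|\le K\tau^{1-J}$ on $\cS(t_1)$.

If $q$ has order at most $N-J-3$, this bound applies to $\cD^Jq$. Along a trajectory,
\[
q(t)-q(0)=\sum_{j=1}^{J-1}\frac{t^j}{j!}\cD^jq(0)+\int_0^t\frac{(t-s)^{J-1}}{(J-1)!}\cD^Jq(s)\,ds .
\]
Since $t-s\le2\tau(s)$, the integrand is bounded by $K$. Thus $|q(t)-q(0)|\le K\tau_0$.

It remains to treat $\G^\beta n$. For $b\ge1$, it equals $\G^\beta\phi Bx$, which is already covered. For $b\le1$, the function $1/m$ is bounded and
\begin{equation}\label{eq:nm}
\cD(n/m)=\om/m^2 .
\end{equation}
We apply $\G^\beta$ to this identity and integrate. The Leibniz rule for $n=m\cdot(n/m)$ gives the claim.
\end{proof}

We now fix $N=2J+16$, so that $N-J-3\ge N/2+5$. We then choose $\tau_*$ so small that $K\tau_*\le\frac12$. Proposition \ref{prop:descent} improves $M_j+1$ to $M_j+\frac12$ in \eqref{eq:boot}.

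\section{Construction of the solution and its properties}\label{sec:constr}

In this section, we prove Theorem \ref{thm:lift}.

\subsection{Continuation up to the first shock}
Let $T$ be the supremum of the times $t_1\le2\tau_0$ for which there is a solution as in Section \ref{sec:EE}. Proposition \ref{prop:LWP}, applied on $S_{2r(0)}$, shows that $T>0$. Lemma \ref{lem:out} shows that $T\le\tau_0/0.9$.

Suppose that $\tau(T^-)>0$. Then \eqref{eq:boot} and the decay statement after Lemma \ref{lem:stab} bound $\cN$ on $[0,T)$. We apply Proposition \ref{prop:LWP} at a time $t_0<T$, with
\begin{equation}\label{eq:restart}
r_0=r(t_0),\qquad \beta_0=1.27\,r_0/\tau(t_0),\qquad \beta=1.3\,r_0/\tau(t_0).
\end{equation}
This is allowed by \eqref{eq:speeds}, and $\Delta$ is bounded below as $t_0\to T$. The new solution agrees with the old one by uniqueness.

The inequality $\tau'\le-0.9$ persists slightly beyond $T$, because it came from $|Au+1|\le\frac1{15}$. Since $1.35>1.3$, we have $r(t)<r_0-\beta(t-t_0)$ for small $t-t_0>0$. Taking $t_0$ close to $T$, we obtain a solution that is smooth on $\cS(t_1)$ for some $t_1>T$. The improved form of \eqref{eq:boot} and continuity contradict the definition of $T$. Hence $\tau(T^-)=0$. The bounds by $K$ in Theorem \ref{thm:lift} follow from \eqref{eq:boot}.

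\subsection{Smoothness at the final time}
The exponent $J$ depends only on the bounds for quantities of order at most $3$. Therefore the proofs of Propositions \ref{prop:EE} and \ref{prop:descent} give the following statement for every even $N'\ge N$, with no further smallness. If the quantities of order at most $N'/2+2$ are bounded for $t<T$, then so are those of order at most $N'-J-3$. Since $N'-J-3\ge N'/2+5$, induction shows that all quantities are bounded.

This bounds all derivatives of $X$ for $b\ge1$. For $b\le1$, suppose that $B^i\G^\beta(u,\om,m,n)$ is bounded for all $\beta$ and $i\le j$. The identities \eqref{eq:B} and $Bm=An$ give the bounds with $i=j+1$ for $u,\om,m$. Then \eqref{eq:nm} gives them for $n$. Thus $X$ extends smoothly to $t=T$, with bounded derivatives.

\subsection{Analyticity in the Eulerian variables}\label{sec:analytic}
Fix $t_1<T$. System \eqref{eq:SL} is invariant under
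\begin{equation}\label{eq:dil}
(u,\ell)\mapsto\big(u(t,x,e^\sigma b),\ \ell(t,x,e^\sigma b)-\sigma\big).
\end{equation}
The datum is holomorphic for $b$ in a sector. Hence \eqref{eq:dil} defines compatible data for small complex $\sigma$, with outer state $\ell_e-\sigma$.

We claim that the corresponding solutions $(u^\sigma,\ell^\sigma)$ exist on $[0,t_1]$ for small $|\sigma|$. The solution with $\sigma=0$ satisfies the hypotheses of Proposition \ref{prop:LWP} with the parameters \eqref{eq:restart}, strictly and uniformly for $t_0\le t_1$. We divide $[0,t_1]$ into finitely many short intervals. Suppose that, at the left endpoint of one of them, the data on $S_r$ converge to those for $\sigma=0$, with all derivatives and with uniform exponential decay. Proposition \ref{prop:LWP} gives solutions on this interval, with uniform bounds. At the right endpoint, $S_r$ lies strictly inside the strip of existence. Lemma \ref{lem:stab} and interpolation give the same convergence there. The claim follows by induction, with uniform bounds and decay on $S_{r(t)/2}$. For small $|\sigma|$, the flow is outgoing on these smaller strips as well.

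For small complex $h$, the invariance \eqref{eq:dil} shows that
\[
\big(u^\sigma+hb\pa_bu^\sigma,\ \ \ell^\sigma+h(b\pa_b\ell^\sigma-1)\big)
\]
solves \eqref{eq:SL} up to $O(|h|^2)$. Its datum differs from that of $(u^{\sigma+h},\ell^{\sigma+h})$ by $O(|h|^2)$. By Lemma \ref{lem:stab}, the solution is complex differentiable in $\sigma$. For real $\sigma$, it is given by \eqref{eq:dil}, by uniqueness. Therefore $(u,\ell)$ extends holomorphically to a sector in $b$, and all derivatives of $(u-U,\ell-\ell_e)$ decay exponentially there.

The function $Y$ in \eqref{eq:Y} satisfies $\Re\pa_bY>0$ on a thin sector, so it is injective in $b$. By Koebe's theorem, its image contains the disc of center $Y(t,x,b)$ and radius $cb$, for each $b>0$. Also,
\[
|Y(t,x,b)-Y(t,\Re x,b)|\les|\Im x|\,b,\qquad Y(t,\Re x,b)\asymp b .
\]
For small $|\Im x|$, the image therefore contains a fixed sector. Inverting $Y$, we obtain an analytic solution of \eqref{eq:P}.

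\subsection{Uniqueness}
Suppose that two analytic solutions agree up to time $t_0$. We label the particles by their positions at that time. We have $|v|\les|y|$, and all $y$-derivatives of $u$ decay exponentially. Hence, for a short time, both maps $X$ are holomorphic for $a$ in a thin strip, have bounded derivatives, and satisfy $\Re X_a\ge\frac12$. They give two solutions of \eqref{eq:SL} with the same data, which agree by Lemma \ref{lem:stab}. This completes the proof of Theorem \ref{thm:lift}. \qed

\section{Stable blowup and self-similar profiles}\label{sec:blowup}

We prove Theorems \ref{thm:main} and \ref{thm:odd} together, and refer to them as the cases $i=1$ and $i=2$. Subscripts on $X$ denote Lagrangian derivatives.

\subsection{Initial data}
We first construct a compatible background. For $X_0=a$, the $j$-th compatibility condition expresses $\pa_b^{2j}U_0|_{b=0}$ through normal derivatives of lower order. We set the odd normal derivatives equal to zero and solve recursively. The resulting coefficients are bounded and holomorphic for $|\Im a|\le\frac12$. By the Borel--Ritt theorem, every power series with coefficients in a Banach space is the Taylor series, at the vertex, of a function that is holomorphic in a bounded sector and has bounded derivatives. We apply it in the variable $b/(1+b)$. This gives a Lagrangian datum $(a,W)$ with
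\[
W=U(0,a)+e^{-2b}W_1(a,b),
\]
where all derivatives of $W_1$ are bounded on $\Omega_{1/10}$. If $U$ is odd, we take $W$ odd in $a$.

Let $g(b)=\exp(-2(b-2)^2/b)$. It is flat at $b=0$, decays like $e^{-2b}$, and has a nondegenerate maximum $g(2)=1$. We define
\begin{equation}\label{eq:data}
\bar X=a-g\sin a+\iota(b-2)^2g,\qquad \bar U=(1-g)W+g\big(\iota(U(0,0)-1)-\sin a\big),
\end{equation}
where $\iota=1$ if $i=1$ and $\iota=0$ if $i=2$. The function $\bar X_a=1-g\cos a$ vanishes only at $p_0=(0,2)$, where its Hessian is positive definite. Also $\bar U_a(p_0)=-1$. We can therefore fix $\kappa>0$ so that the implication in \eqref{eq:compress} holds for all data that are $C^1$-close to $(\bar X,\bar U)$.

Let $X_0=\bar X+\e g\sin a$, so that $\inf\pa_aX_0=\e$. We define $Y_0$ by \eqref{eq:Y}, and set
\[
\Phi_0=(X_0,Y_0),\qquad \bar u_0=\bar U\circ\Phi_0^{-1}.
\]
Since $g$ is flat at the wall, $\bar u_0$ is compatible. A datum satisfying \eqref{eq:open} corresponds to the Lagrangian datum $(X_0,U_0)$ with $U_0=\bar U+f$.

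\subsection{Choice of material lines}

\begin{prop}\label{prop:fold}
For suitable $k$ and small $\e$, there are labels for which Theorem \ref{thm:lift} applies and the following hold. The function $m(T,\cdot)\ge0$ has exactly one zero $p_*$, which is near $p_0$ and nondegenerate. At $(T,p_*)$,
\begin{equation}\label{eq:fold}
X_a=X_b=X_{aa}=X_{ab}=0,\qquad c_1:=-X_{ta}>0,\qquad c_2:=\tfrac16X_{aaa}>0 .
\end{equation}
If $i=1$, then $c_3:=\frac12X_{bb}>0$. If $i=2$, then $X$ is odd in $a$, $p_*$ lies on $a=0$, and $c_3:=\frac12X_{abb}>0$.
\end{prop}

\begin{proof}
Let $i=2$. We apply Theorem \ref{thm:lift} directly, and $X$ is odd by uniqueness. The bounds by $K$ show that $m(T,\cdot)$ is $O(\e)$-close to $\bar X_a$, uniformly everywhere and in $C^3$ near $p_0$. Thus it has a unique nondegenerate minimum, which lies on $a=0$ by evenness. All claims follow.

Let $i=1$. Let $\Psi_s$ be the flow of the divergence-free field
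\[
V=\big(-g'(b)(1-\cos a),\ g(b)\sin a\big).
\]
For $|s|\le s_0$, with $s_0$ small, $\Psi_s$ maps $\Omega_{1/20}$ into $\Omega_{1/10}$ and equals the identity to infinite order at the wall. The Lagrangian datum $(X_0,U_0)\circ\Psi_s$ describes the same $u_0$, with the labeling $\Phi_0\circ\Psi_s$. These data satisfy the norm bounds and the implication in \eqref{eq:compress} uniformly. This fixes $L$, then $k$, and then $L'$.

For a function $Z(a,b)$, put
\[
\Lambda(Z,s)=\inf\pa_a(Z\circ\Psi_s).
\]
Suppose that $Z$ is close to $\bar X$, in $C^1$ everywhere and in $C^4$ near $p_0$. For small $s_0$, the infimum is attained at a unique nondegenerate point near $p_0$. Writing $Z^s=Z\circ\Psi_s$, we have $\pa_sZ^s=V\cdot\nabla Z^s$. At the minimum point $\nabla\pa_aZ^s=0$, so
\begin{equation}\label{eq:env}
\pa_s\Lambda=-g'(b)\sin a\cdot\Lambda+g(b)\cos a\cdot\pa_bZ^s .
\end{equation}
The flow fixes $p_0$, and its differential there maps $(1,0)$ to $(1,s)$ and fixes $(0,1)$. Hence $\pa_a\bar X^s(p_0)=0$ and $\pa_b\pa_a\bar X^s(p_0)=2s$. It follows that $\Lambda(\bar X,s)<0$ for $0<|s|\le s_0$.

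Let $I=\{|s|\le s_0:\Lambda(X_0,s)>0\}$. This set contains $0$, and $\Lambda(X_0,s)\les\e$ on it. For small $\e$ and each $s\in I$, Theorem \ref{thm:lift} gives an analytic solution up to a time $T_s\les\e$. By uniqueness, these are restrictions of a single solution on $[0,T)$, where $T=\sup_IT_s$.

Let $X$ be its Lagrangian map in the original labels. The uniform bounds by $K$ show that $X$ extends to $t=T$ and stays $O(\e)$-close to $\bar X$ in the above sense. They also give
\[
\pa_t\Lambda(X(t),s)\le-\tfrac12\qquad\text{for }|s|\le s_0 .
\]
For $s\in I$, the function $\Lambda(X(t),s)$ vanishes at $T_s$. For $s\notin I$, it is nonpositive at $t=0$. Therefore $\max_{|s|\le s_0}\Lambda(X(T),s)=0$.

Let $s_*$ be a maximizer. For small $\e$, it is an interior point, since $\Lambda(\bar X,\pm s_0)<0$. By monotonicity in $t$, we have $s_*\in I$ and $T_{s_*}=T$. We now use the labels given by $s_*$. Since $\Lambda=\pa_s\Lambda=0$, identity \eqref{eq:env} yields $X_b=0$ at the minimum point $p_*$ of $m(T,\cdot)$. The other equalities in \eqref{eq:fold} say that $m$ and $\nabla m$ vanish at $p_*$. The signs follow from $\bar U_a=-1$, $\bar X_{aaa}=1$, and $\bar X_{bb}=2$ at $p_0$.
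\end{proof}

We keep these labels from now on, and write $d=T-t$ and $(\tilde a,\tilde b)=(a,b)-p_*$. Since $\cD m\le-\frac12$ near $p_*$,
\begin{equation}\label{eq:mlow}
m\gtrsim\min(1,\ d+\tilde a^2+\tilde b^2).
\end{equation}
Statement (i) follows from Theorem \ref{thm:lift}, Proposition \ref{prop:fold}, and \eqref{eq:mlow}. Indeed, $\pa_y^ju=D^jX_t$ is a polynomial in the derivatives of $X$. Moreover, $m$ is bounded below near the wall and wherever $x$ stays away from $x_*(T)$.

We also need decay that is uniform up to time $T$. On the real domain,
\[
\cD(u-U)=D^2(u-U)-(u-U)U_x,\qquad D^2e^{-b}=(m^2-Dm)e^{-b}.
\]
The maximum principle with the barrier $Ce^{Ct-b}$, followed by interpolation, gives
\begin{equation}\label{eq:decay}
|u-U|\les e^{-b},\qquad |\om|\les e^{-b/2}.
\end{equation}

\subsection{Convergence to the profiles}
Now that $X$ is known to be smooth, we can justify the expansion of \cite{VS2,VC}, as was done in \cite{CGM} for the inviscid system. Put $\lambda_1=(c_1/c_2)^{1/2}$ and $c_x=c_1\lambda_1$. Let
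\[
(p,\lambda_2)=\big(\tfrac34,(c_x/c_3)^{1/2}\big)\ \text{ if } i=1,\qquad
(p,\lambda_2)=\big(\tfrac12,(c_1/c_3)^{1/2}\big)\ \text{ if } i=2,
\]
and $c_y=\lambda_2/c_1$. We set $\tilde a=\lambda_1d^{1/2}\sa$ and $\tilde b=\lambda_2d^p\sbb$. Taylor's formula and \eqref{eq:fold}, together with oddness when $i=2$, give
\begin{equation}\label{eq:taylor}
\frac{X-x_*(t)}{c_xd^{3/2}}\to F_i(\sa,\sbb),\qquad
\frac m{c_1d}\to\pa_{\sa}F_i(\sa,\sbb),\qquad
\frac{u-\dot x_*(t)}{c_xd^{1/2}}\to-\sa,
\end{equation}
locally uniformly in $(\sa,\sbb)$.

To pass to the limit in \eqref{eq:Y}, we estimate the set where $m$ is small. If $m\le\lambda\ll1$, then $d+\tilde a^2+\tilde b^2\les\lambda$, by \eqref{eq:mlow}. For $i=1$, Taylor's formula then gives
\begin{equation}\label{eq:level}
|x-x_*(t)-c_3\tilde b^2|\les\lambda^{3/2}.
\end{equation}
In both cases, for fixed real $(t,x)$, the set $\{b:m\le\lambda\}$ therefore has measure $O(\lambda^p)$. Summing over dyadic values of $m$, we get
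\begin{equation}\label{eq:tail}
\int_0^{b_1}\mathbf 1_{\{m\ge\lambda\}}\,m^{-q}\,db\les_q b_1+\lambda^{p-q}\qquad(q\ge1).
\end{equation}

Let $x=x_*(t)+c_xd^{3/2}\xi$, with $\xi$ bounded. For fixed $R$, the set $\{m\le Rd\}$ lies in a bounded range of $(\sa,\sbb)$, by \eqref{eq:mlow} and \eqref{eq:level}. On this set we use \eqref{eq:taylor}. By \eqref{eq:tail}, the rest of a bounded interval in $b$ contributes $O(R^{p-1})+o(1)$ to $d^{1-p}Y$. Write $p_*=(a_*,b_*)$. Letting $d\to0$ and then $R\to\infty$, we obtain
\begin{equation}\label{eq:Ylim}
\frac{Y(t,x,b_*+\lambda_2d^p\sbb)}{c_yd^{p-1}}\to H_i(\xi,\sbb),\qquad
\frac{Y(t,x,b_1)}{c_yd^{p-1}}\to\cY_i(\xi)\quad\text{for fixed }b_1>b_*,
\end{equation}
locally uniformly. Both $Y$ and $H_i$ increase strictly in their last variable, so we may invert the first limit. Together with \eqref{eq:taylor} and \eqref{eq:profile}, this proves \eqref{eq:conv} and the first limit in \eqref{eq:conv2}.

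The derivative of $u$ at fixed $y$ is
\begin{equation}\label{eq:ux}
u_x\big|_y=\frac{Au}m-\om\,\pa_xY .
\end{equation}
For $i=2$, we have $\om=0$ on the axis, so $-d\,u_x|_y\to(1+\sbb^2)^{-1}$ there. Since $\eta=H_2(0,\sbb)=\frac\pi2+\arctan\sbb$, this limit equals $\sin^2\eta$. Theorem \ref{thm:odd} is proved.

\subsection{Separation and the gradient rate}
Let $i=1$. We have
\[
\int_0^\infty(U-u)\,dy=\int_0^\infty\frac{U-u}m\,db .
\]
By \eqref{eq:decay} and the argument for \eqref{eq:Ylim}, the first claim in (iii) holds with
\[
c_*=c_y\big(U(T,x_*(T))-\dot x_*(T)\big).
\]
The bracket is close to $1$, because $\bar X(p_0)=0$ and $\bar U(p_0)=U(0,0)-1$.

Next, $\pa_xY=-\int_0^bm^{-3}Am\,db'$ and $|Am|\les m^{1/2}$. Estimate \eqref{eq:tail} with $q=\frac52$ and $\lambda\asymp d$ gives $|\pa_xY|\les b+d^{-7/4}$. By \eqref{eq:ux} and \eqref{eq:decay}, we conclude that $\|u_x\|_{L^\infty}\les d^{-7/4}$.

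For the lower bound, fix $b_1=b_*+\beta$, with $\beta>0$ small. Consider the point $(t,x,b)=(T,x_*(T),b_1)$. We have $X(T,a_*,b_1)-x_*(T)=O(\beta^2)$, so \eqref{eq:mlow} gives $|\tilde a|\les\beta^{2/3}$ at this point. Consequently,
\[
m=O(\beta^{4/3}),\qquad n=2c_3\beta+O(\beta^{4/3}),\qquad
\om=mBu-nAu=2c_1c_3\beta+O(\beta^{4/3})\ne0 .
\]
Near this point, $|\om|$ and $m$ are bounded below. The function $\cY_1$ is not constant, since it is positive and tends to $0$ as $\xi\to-\infty$. By \eqref{eq:Ylim} and the mean value theorem, $|\pa_xY(t,x,b_1)|\gtrsim d^{-7/4}$ at some $x=x_*(t)+O(d^{3/2})$. Formula \eqref{eq:ux} now gives $\|u_x\|_{L^\infty}\gtrsim d^{-7/4}$. In particular, $T$ is the maximal time of existence. Theorem \ref{thm:main} is proved. \qed

\appendix

\section{Local well-posedness}\label{app}

We prove Proposition \ref{prop:LWP}. Take $\varpi=1$ and $r(t)=r_0-\beta(t-t_0)$, and restrict the time so that $r\ge r_0/2$. For $f=u-\phi U$ and $\lambda=\ell-\ell_e$, system \eqref{eq:SL} becomes
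\begin{equation}\label{eq:A}
\cD f=m^2f_{bb}+F,\qquad \cD\lambda=f_x+G,\qquad f|_{b=0}=0,
\end{equation}
where
\[
F=(1-\phi)P-\phi(u-U)U_x+m^2(\phi''U+\lambda_bu_b),\qquad G=(\phi-1)U_x-(u-U)\pa_x\ell_e .
\]

\paragraph{\bf Approximation}
Let $\pi_\nu$ project onto the Fourier modes $|k|\le\nu$ in $x$. Let $\Pi_\nu$ be its composition with the cutoff to $[0,\nu]$ of the sine transform in $b$. We apply $\Pi_\nu$ to the first equation and its datum, and $\pi_\nu$ to the second equation and its datum. This gives an ODE in a Banach space, with $\lambda$ in $H^1_b$. The projections are orthogonal for every $r$ and commute with $\pa_x$. Moreover, $\pi_\nu$ commutes with $\pa_b$, and $\Pi_\nu$ commutes with the Dirichlet operator $\pa_b^2$. Hence they disappear from the identities below.

\paragraph{\bf Energy estimates}
Set
\[
\cH^2=\|\pa_x^5f_b\|^2+\sum_{j\le4}\|\pa_x^jf_{bb}\|^2,\qquad
\mathcal Z=\sum_{j\le4}\|\pa_x^j\lambda\|_{L^2_xL^\infty_b}.
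\]
We work on a time interval on which
\begin{equation}\label{eq:Aboot}
\cN\le R,\qquad \mathcal Z\le2\mathcal Z(t_0)+1,\qquad |\Im u|\le\tfrac12(\beta_0+\beta),\qquad |\Im\ell|\le\pi/8 .
\end{equation}
Then \eqref{eq:out} holds with a fixed $\gamma>0$. We estimate each product as $L^2\cdot L^\infty$ or as $L^2_xL^\infty_b\cdot L^\infty_xL^2_b$, using
\[
\|h\|_{L^\infty_xL^2_b}\les\sum_{j\le2}\|\pa_x^jh\|,\qquad \|h\|_{L^2_xL^\infty_b}^2\le2\|h\|\,\|h_b\| .
\]

We pair $\pa_x^j$ of the first equation with $\pa_x^jf$ for $j\le5$, and with $-\pa_x^jf_{bb}$ for $j\le4$. In the second pairing, we move one $b$-derivative onto $\pa_x^j\cD f$, which vanishes on the wall. We apply the derivatives in \eqref{eq:N} to the second equation and pair with the same derivatives of $\lambda$. We then use \eqref{eq:T} throughout.

The commutators with $u\pa_x$, the derivatives of $G$, and $\pa_x^jF$ for $j\le4$ have norms at most $C_R(1+\cH)^{1/2}$. For $j\le4$, the viscous term in the first pairing is at most $C_R\cH$. In the second pairing,
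\[
\Re\la\pa_x^j(m^2f_{bb}),-\pa_x^jf_{bb}\ra\le-c\|\pa_x^jf_{bb}\|^2+C\sum_{i<j}\|\pa_x^if_{bb}\|^2,
\]
where $c,C$ depend on $\mathcal Z(t_0)$ but not on $R$.

For $j=5$, we write the viscous terms as $m\om_b$ and integrate by parts in $\la m\pa_b\pa_x^5\om,\pa_x^5f\ra$. We have
\[
\|\pa_x^5\om-m\pa_x^5f_b\|+\|\pa_x^5f\|_{L^2_xL^\infty_b}\le C_R(1+\cH)^{1/2},\qquad
\sum_{j\le4}\|\pa_x^j\om_b\|\le C_R(1+\cH).
\]
This pairing therefore contributes at most $-c\|\pa_x^5f_b\|^2+C_R(1+\cH)^{3/2}$.

We add the identities with weights that decrease sufficiently fast in $j$. The identities for $\lambda$ receive a further small factor, so that \eqref{eq:H} and the boundary terms absorb the source $f_x$. The weights do not depend on $R$. We obtain an energy $\tilde\cN^2\asymp\cN^2$ such that
\[
\tfrac d{dt}\tilde\cN^2+c\cH^2\le C_R .
\]
Fix $R$ to be a large multiple of $1+\cN(t_0)$. The equations bound $\pa_x^j\pa_t(f,\lambda)$ in $L^2_tL^2$ for $j\le4$. By interpolation, $\pa_x^j(f,\lambda)$ changes by $O((t-t_0)^{1/4})$ in $L^2_xL^\infty_b$. Thus, for large $\nu$, \eqref{eq:Aboot} persists for a time $\Delta$ with the stated dependence. The Aubin--Lions lemma gives a limit as $\nu\to\infty$, which solves \eqref{eq:A}.

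\paragraph{\bf Higher regularity}
We use the classical estimates for parabolic systems \cite[Chapter VII]{LSU} in the following form. Consider $\pa_t-c_1\pa_b^2-c_2\pa_b$ on the half-line, with bounded complex coefficients, $\Re c_1\ge c>0$, a Dirichlet condition, and a smooth compatible datum. If $c_1$ is uniformly continuous and the source is bounded, the solution lies uniformly locally in $W^{2,1}_p$ for every finite $p$. If the coefficients and the source lie in the parabolic H\"older class $C^{j+1/2}$, the solution lies in $C^{j+5/2}$. The norms are controlled in both cases.

On smaller strips, Cauchy's estimates control any number of $x$-derivatives. Backward trajectories from such strips stay away from the edges. The identity $\cD\ell_b=u_{xb}-u_b\ell_x$ and the bound on $\cH$ show that $\ell_b$ is bounded. For fixed $x$, we have
\[
u_t-m^2u_{bb}-m^2\ell_bu_b=P-uu_x .
\]
The $W^{2,1}_p$ estimate gives $u\in C^{3/2}$. If $u\in C^{j+3/2}$, then integrating $\cD\ell=u_x$ along trajectories gives $\ell\in C^{j+3/2}$ on a slightly smaller strip. The H\"older estimate then gives $u\in C^{j+5/2}$. Induction on $j$ completes the proof. \qed

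\end{document}
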